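\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theoremA}{Theorem}
\newcommand{\stat}[1]{\medskip\noindent{\bf #1}\ \begingroup\itshape}
\newcommand{\estat}{\endgroup\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\uu}{\mathsf u}
\newcommand{\ga}{\mathsf a}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\vf}{\varphi}
\newcommand{\dto}{\overset{\mathfrak d}{\longrightarrow}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Local time distributions in infinite ergodic theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A real analytic $\R$-extension of the horocycle flow of a compact hyperbolic surface is shown to be ergodic whenever its cocycle has zero mean and grows faster than logarithmically. We find the distributional limits of its ergodic integrals. They are local times of the Bufetov--Forni cocycles, and every index of regular variation in $(0,1)$ occurs.
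\end{abstract}
\maketitle

\section*{\S0 Introduction}

Let $H=(H_t)$ be a conservative, ergodic flow preserving an infinite, $\s$-finite measure $m$. Put $S_T(F):=\int_0^TF\circ H_t\,dt$ and $m(F):=\int F\,dm$. No normalization makes $S_T(F)$ converge almost everywhere to a positive, finite limit, so one looks for limits in law.

We use the terminology of [A1], [A2]. The notation $F_T\dto Y$ ({\it strong distributional convergence}) means that $F_T$ tends to $Y$ in law under every probability $P\ll m$. The flow is {\it distributionally stable} if there are $a(T)>0$ and a random variable $0<Y<\infty$ with
$$\tfrac1{a(T)}S_T(F)\dto m(F)\,Y\qquad\forall\ F\in L^1(m)_+ .$$

Markov systems give Mittag-Leffler limits [DK]. Aaronson and Weiss [AW] built examples with an arbitrary limit, all with $a(T)$ regularly varying of index $1$. The problem remains of finding the limits for the systems which arise in geometry.

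For group extensions of parabolic systems, the known answer is an exponential $\chi^2$ law, with $a(T)\propto T/(\log T)^{D/2}$. It was found by Ledrappier and Sarig [LS] for horocycle flows on $\mathbb Z^D$-covers, and by Aaronson and Sarig [AS] for random walk adic transformations. See also [ADDS], [CR] and the recent papers [ACRT], [DS]. In all these works the cocycle grows {\it logarithmically}. Renormalization turns it into a Birkhoff sum of length about $\log T$ over a hyperbolic system, and a Gaussian local limit theorem applies.

Logarithmic growth is exceptional. Over a horocycle flow it requires infinitely many linear conditions on the cocycle, and all other smooth cocycles grow like a power of $T$ [FF]. Then there is no Gaussian approximation, and even ergodicity is in doubt: Fr\k{a}czek and Ulcigrai [FU] found $\mathbb Z$-extensions of translation flows, with power growth, which are non-ergodic in almost every direction.

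This paper treats the case of power growth over horocycle flows.

Let $M$ be the unit tangent bundle of a compact, connected, oriented hyperbolic surface, with normalized volume $\mu$. Write $x\mapsto x\uu_t$ for the horocycle flow, and $x\mapsto x\ga_T$ for the geodesic flow at time $\log T$. For $f:M\to\R$ with zero mean, set
$$f_t(x):=\int_0^tf(x\uu_r)\,dr,\qquad H_t(x,z):=(x\uu_t,\ z+f_t(x)).$$
The flow $H$ on $M\times\R$ is the {\it real extension} defined by $f$. It preserves $dm:=d\mu\,dz$.

Suppose that $f$ is smooth and that $\sup_M|f_T|$ is not $O(\log T)$. Bufetov and Forni [BF] showed that
$$\frac{f_{Tr}(x)}{\s(T)}-\Phi^{\zeta_T}(x\ga_T,r)\xrightarrow[T\to\infty]{}0 .$$
Here $\s(T)$ has order $T^\beta$ with $0<\beta<1$, or $\sqrt T\log T$. The phase $\zeta_T$ moves in a compact abelian group $\K$, which is trivial unless $\s(T)=\sqrt T$. The $\Phi^\zeta$ $(\zeta\in\K)$ are H\"older continuous cocycles. These objects are described in \S1.

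\begin{theoremA}
Let $f:M\to\R$ be real analytic with zero mean, and suppose that $\sup_M|f_T|$ is not $O(\log T)$.
\begin{enumerate}
\item[(a)] The real extension $H$ is conservative and ergodic.
\item[(b)] For every $\zeta\in\K$, the local time
$$Y_\zeta(y):=\lim_{\e\to0}\tfrac1{2\e}\Leb\{r\in[0,1]:\ |\Phi^\zeta(y,r)|\le\e\}$$
exists as a limit in $\mu$-measure, and $0<Y_\zeta<\infty$ a.e.
\item[(c)] For every $F\in L^1(m)$,
$$\frac{\s(T)}T\,S_T(F)(x,z)-m(F)\,Y_{\zeta_T}(x\ga_T)\xrightarrow[T\to\infty]{}0$$
in measure on sets of finite measure.
\item[(d)] If $T_i\to\infty$ and $\zeta_{T_i}\to\zeta$, then
$$\frac{\s(T_i)}{T_i}\,S_{T_i}(F)\dto m(F)\,Y_\zeta\qquad\forall\ F\in L^1(m)_+ .$$
In particular, when $\K$ is trivial, $H$ is distributionally stable with $a(T)=T/\s(T)$.
\end{enumerate}
The same holds for $f\in C^\infty(M)$, provided that its expansion {\rm(1.1)} has finitely many leading terms. This is automatic unless $\s(T)=\sqrt T$.
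\end{theoremA}

If the Laplacian of the surface has an eigenvalue in $(0,\frac14]$, then $\K$ is trivial for all smooth, zero mean $f$ outside a proper closed subspace.

As far as we know, neither ergodicity nor a limit law for $S_T$ was known for these extensions. Power normalizations do occur for horocycle flows on surfaces of infinite area [MS], where they come from the limit set of the group rather than from a cocycle.

The main step is a substitute for the local limit theorem. We estimate the time which $f_t(x)$ spends at a given level by a second moment, as in Berman's approach to local times [Be]. Randomness is replaced by transversality, in the spirit of [PS] and [T]. The parameters come from sliding a horocycle arc along the weak stable foliation, a device which goes back to Marcus [Ma]. Transversality fails for some arcs. The new point is an estimate of Sard type, which shows that few points are the origin of such an arc.

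In \S1 we recall the expansion of $f_T$. In \S2 we differentiate ergodic integrals with respect to the arc, and in \S3 we prove the Sard estimate. The theorem is proved in \S4, and \S5 contains applications.

\section*{\S1 The limit cocycles}

\subsection*{Notation}
Write $M=\Gamma\backslash PSL(2,\R)$, with the metric coming from a left invariant Riemannian metric on the group. The matrices
$$U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad X=\begin{pmatrix}\frac12&0\\0&-\frac12\end{pmatrix},\qquad V=\begin{pmatrix}0&0\\1&0\end{pmatrix}$$
are regarded as divergence free vector fields on $M$. We have $\uu_t=e^{tU}$ and $\ga_R=e^{(\log R)X}$, so that
$$\ga_R\uu_t=\uu_{Rt}\ga_R,\qquad \ga_R^{-1}V\ga_R=RV .$$
The horocycle flow is minimal and uniquely ergodic [Fu], and the geodesic flow is mixing.

For a function $g$ on $M$ put $g_t(x):=\int_0^tg(x\uu_r)\,dr$. We use the operator
$$Zg:=g-Xg .$$
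The letters $C,c,\delta$ denote positive constants which may change from line to line. They may depend on $f$ and on the fixed test functions.

\subsection*{The expansion of ergodic integrals}
Let $\Sigma$ be the set of $s\in\mathbb C$ for which $s(1-s)$ is a non-zero eigenvalue of the Laplacian of the surface. It lies in $(0,1)\cup(\frac12+i\R)$ and has finitely many real points.

The next result is due to Flaminio and Forni [FF] and Bufetov and Forni [BF]. For this form of it, see Ravotti [R].

\stat{1.1 Expansion theorem.}
There is $q\in\mathbb N$, and there are linear maps $g\mapsto\phi_s[g]$ $(s\in\Sigma)$ and $g\mapsto\phi_*[g]$ from the smooth, zero mean functions to $C(M)$, such that
$$\|\phi_*[g]\|_\infty+\sum_{s\in\Sigma}\|\phi_s[g]\|_\infty\le C\|g\|_{C^q}$$
and, uniformly in $x\in M$ and $T\ge1$,
\begin{multline}\tag{1.1}
g_T(x)=\sum_{s\in\Sigma}T^s\phi_s[g](x\ga_T)+\sqrt T\log T\ \phi_*[g](x\ga_T)\\+O\big(\|g\|_{C^q}(1+\log T)\big).
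\end{multline}
The map $\phi_s$ is non-zero, and depends only on the component of $g$ in the Casimir eigenspace with eigenvalue $s(1-s)$. Likewise $\phi_*$ depends only on the component with eigenvalue $\frac14$, and is non-zero if $\frac12\in\Sigma$.
\estat

The coefficients in (1.1) are unique. To see this, fix $y=x\ga_T$ and use uniqueness of absolutely convergent trigonometric series in $\log T$.

The ergodic integral of $g(\,\cdot\,\ga_\rho)$ at $(x,T)$ is $\rho\,g_{T/\rho}(x\ga_\rho)$. Comparing coefficients and differentiating at $\rho=1$ gives
\begin{equation}\tag{1.2}
\begin{gathered}
\phi_s[Zg]=s\,\phi_s[g]\quad(s\ne\tfrac12),\qquad \phi_*[Zg]=\tfrac12\phi_*[g],\\
\phi_{1/2}[Zg]=\tfrac12\phi_{1/2}[g]+\phi_*[g].
\end{gathered}
\end{equation}

\subsection*{Leading terms}
Fix $f$ as in the theorem. Its coefficients do not all vanish, and there are two cases.

\smallskip\noindent$\bullet$\ If $\phi_*[f]\ne0$, and $\phi_s[f]=0$ for all real $s>\frac12$, put
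$$\beta:=\tfrac12,\quad \s(T):=\sqrt T\log(e+T),\quad \Sigma_f:=\{\tfrac12\},\quad\vf_{1/2}:=\phi_*[f].$$

\noindent$\bullet$\ Otherwise put $\beta:=\max\{\Re s:\phi_s[f]\ne0\}$ and
$$\s(T):=T^\beta,\quad \Sigma_f:=\{s:\ \Re s=\beta,\ \phi_s[f]\neq0\},\quad\vf_s:=\phi_s[f].$$

The {\it leading terms} are those indexed by $\Sigma_f$. In both cases $\s$ is increasing, $\s(R)\ge R^\beta$, and for each $\e>0$,
\begin{equation}\tag{1.3}
\begin{aligned}
&\s(\rho R)\le\rho^\beta\s(R)&&(0<\rho\le1),\\
&\s(\rho R)\ge c_\e\rho^\beta\s(R)&&(R^{\e-1}\le\rho\le1).
\end{aligned}
\end{equation}

Analyticity is used only through the following property:
\begin{equation}\tag{A}
\sum_{s\in\Sigma_f}e^{\e|s|}\|\vf_s\|_\infty<\infty\quad\text{for some }\e>0 .
\end{equation}
This is trivial if $\Sigma_f$ is finite. If $f$ is real analytic, then $\|Z^lf\|_{C^q}\le C^{l+1}l!$. By (1.2), $\sum_{s\in\Sigma_f}|s|^l\|\vf_s\|_\infty\le C^{l+1}l!$, and (A) follows.

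Let $\zeta_T:=(T^{i\Im s})_{s\in\Sigma_f}$, and let $\K$ be the closure of $\{\zeta_T:T>0\}$ in the product of circles. Each element of $\K$ is a limit of $\zeta_T$ along a sequence $T\to\infty$, and also along a sequence $T\to0$. For $r>0$ and $\zeta=(\zeta(s))\in\K$ define
$$\Phi_s(y,r):=r^s\vf_s(y\ga_r),\qquad \Phi^\zeta:=\sum_{s\in\Sigma_f}\zeta(s)\Phi_s ,$$
with value $0$ at $r=0$. The function $\Phi^\zeta(y,r)$ is real, and continuous in $(\zeta,y,r)$.

Let $\mathcal A$ be the space of functions $g=Q(Z)f$, where $Q$ is a real polynomial. By (1.1) and (1.2), each such $g$ satisfies
\begin{equation}\tag{1.4}
|g_t(x)|\le C_g\,\s(t)\qquad(x\in M,\ t>0),
\end{equation}
\begin{equation}\tag{1.5}
\frac{g_{Tr}(y\ga_T^{-1})}{\s(T)}-\sum_{s\in\Sigma_f}Q(s)\,T^{i\Im s}\,\Phi_s(y,r)\xrightarrow[T\to\infty]{}0 .
\end{equation}
The convergence is uniform for $y\in M$ and bounded $r\ge0$. It follows from (1.5) that each $\Phi^\zeta$ is a cocycle:
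$$\Phi^\zeta(y,r+r')=\Phi^\zeta(y,r)+\Phi^\zeta(y\uu_r,r').$$
By uniqueness of coefficients, so is each $\Phi_s$.

\stat{Lemma 1.2.}
{\rm(i)} Suppose that $\sum_s|c_s|\,\|\vf_s\|_\infty<\infty$, and that for some $y$ we have $\sum_sc_s\Phi_s(y,r)=0$ for all $r\in[0,1]$. Then all $c_s$ vanish.

{\rm(ii)} Let $g=Q(Z)f$, where $Q$ has no zero in $\Sigma_f$. Then for some $c>0$ and all large $R$,
$$\max_{0\le t\le R}|g_t(x)|\ge c\,\s(R)\qquad\forall\ x\in M.$$
\estat

\begin{proof}
(i) For $0<r,\rho\le\frac12$, the cocycle identity gives
$$\sum_sc_s\,\rho^{i\Im s}\,\vf_s(y\ga_\rho\uu_{r/\rho})=0 .$$
As $r$ varies, the point $y\ga_\rho\uu_{r/\rho}$ describes a horocycle arc of length $\frac1{2\rho}$. By minimality these arcs become dense in $M$ as $\rho\to0$. Given $T>0$, let $\rho\to0$ in such a way that $\zeta_\rho\to\zeta_T$. We obtain $\sum_sc_sT^{i\Im s}\vf_s\equiv0$. Since $T$ is arbitrary, $c_s\vf_s=0$ for all $s$.

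(ii) If this fails, pass to a subsequence in (1.5) along which $y$ and $\zeta_T$ converge. This gives $\sum_sQ(s)\zeta(s)\Phi_s(y,\cdot)=0$ on $[0,1]$, contradicting (i).
\end{proof}

\section*{\S2 Derivatives along the space of arcs}

An {\it arc} is a segment $\{x\uu_t:0\le t\le R\}$, with {\it origin} $x$ and {\it length} $R$. We give it the coordinates
$$y:=x\ga_R,\qquad\tau:=\log R .$$
The space of arcs $M\times\R$ carries the measure $d\mu(y)\,d\tau=d\mu(x)\,d\tau$. This measure is preserved by the flows of the two vector fields
$$\partial_\tau\qquad\text{and}\qquad D:=W-\partial_\tau,$$
where $W:=V+X$ acts on $y$. Both derivatives are taken in the coordinates $(y,\tau)$.

For $k\ge0$, define the {\it moments} of a smooth function $g$ along an arc by
$$A_k[g]:=\int_0^R\big(1-\tfrac tR\big)^kg(x\uu_t)\,dt=e^\tau\int_0^1(1-r)^kg(y\uu_r\ga_{e^{-\tau}})\,dr .$$
Integration by parts gives
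\begin{equation}\tag{2.1}
A_0[g]=g_R(x),\qquad A_k[g]=k\int_0^1(1-r)^{k-1}g_{Rr}(x)\,dr\quad(k\ge1).
\end{equation}

\stat{Lemma 2.1.}
We have $\partial_\tau A_k[g]=A_k[Zg]$, and
$$DA_k[g]=-A_{k+1}[(2Z+k)g]+kA_k[g]+e^{-\tau}A_k[Vg].$$
The last term is bounded by $\|Vg\|_\infty$.
\estat

\begin{proof}
The first formula is immediate. For the second, put $\tilde g:=g(\,\cdot\,\ga_{e^{-\tau}})$. Applying $W$ to $y\mapsto\tilde g(y\uu_r)$ amounts to applying
\begin{equation}\tag{2.2}
\Ad(\uu_{-r})W=V+(1-2r)X+r(1-r)U
\end{equation}
to $\tilde g$. Now $V\tilde g=e^{-\tau}\widetilde{Vg}$ and $X\tilde g=\widetilde{Xg}$, while $(U\tilde g)(y\uu_r)=\partial_r\,\tilde g(y\uu_r)$. Integrate the term containing $U$ by parts; there are no boundary terms. Use
\begin{align*}
(1-2r)(1-r)^k&=2(1-r)^{k+1}-(1-r)^k,\\
\big(r(1-r)^{k+1}\big)'&=(k+2)(1-r)^{k+1}-(k+1)(1-r)^k .
\end{align*}
The result is
$$WA_k[g]=A_{k+1}[(2X-k-2)g]+A_k[(k+1-X)g]+e^{-\tau}A_k[Vg].$$
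Subtracting the first formula completes the proof.
\end{proof}

\stat{Lemma 2.2.}
Fix $k\ge0$ and $g\in\mathcal A$. For $R\ge1$, consider $F:=A_k[g]/\s(R)$ on the arcs with $|\tau-\log R|\le5$. The following hold with $C$ independent of $R$.

{\rm(i)} $F$ and its derivatives of order at most $2$ along $\partial_\tau$ and $D$ are bounded by $C$.

{\rm(ii)} If the origin is fixed and the length changes by at most $\rho R$, where $\rho\le1$, then $F$ changes by at most $C\rho^\beta$.

{\rm(iii)} $|F(y,\tau)-F(y',\tau)|\le C\dist(y,y')^\beta$.

{\rm(iv)} Let $E\in\{\partial_\tau,D\}$, $\e>0$ and $0<\lambda\le1$. The set of arcs with
$$|\tau-\log R|\le2,\qquad|F|\le\e,\qquad|EF|\ge\lambda$$
has measure at most $C\e\lambda^{-2}$.
\estat

\begin{proof}
(i) By (1.4) and (2.1), moments of functions in $\mathcal A$ are $O(\s(R))$. Apply Lemma 2.1 twice. The terms which contain $V$ carry a factor $e^{-\tau}$, and are $O(1)$ by the trivial bound $|A_k[g']|\le e^\tau\|g'\|_\infty$.

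(ii) This follows from (2.1), (1.4) and (1.3).

(iii) The fields $U,X,W$ span the tangent space, so it is enough to move $y$ along each of them for a short time $\rho$. For $W$, use (i). For $U$, the origin slides along its horocycle by $\rho e^\tau$, and (2.1), (1.4), (1.3) apply. For $X$, note that the arcs $(ye^{\rho X},\tau)$ and $(y,\tau-\rho)$ have the same origin, and use (ii) and (i).

(iv) Cut an orbit segment of $E$ of length $1$ into $O(1/\lambda)$ pieces of length at most $c\lambda$. By (i), if $|EF|\ge\lambda$ at one point of a piece, then $|EF|\ge\lambda/2$ on all of it. In such a piece, $\{|F|\le\e\}$ has length at most $4\e/\lambda$. Now integrate over the starting point of the segment, using invariance of the measure.
\end{proof}

\subsection*{Jets}
Lemma 2.1 suggests the following definitions. For $k,l\ge0$, set
$$f^{k,l}:=Z^l\prod_{i=0}^{k-1}(2Z+i)\,f,\qquad J_{k,l}:=\frac{A_k[f^{k,l}]}{\s(e^\tau)} .$$
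We call $J_{k,l}$ a {\it jet} of {\it degree} $k+l$. We have
\begin{equation}\tag{2.3}
f^{k+1,l}=2f^{k,l+1}+kf^{k,l},
\end{equation}
\begin{equation}\tag{2.4}
\begin{aligned}
\partial_\tau A_k[f^{k,l}]&=A_k[f^{k,l+1}],\\
DA_k[f^{k,l}]&=-A_{k+1}[f^{k+1,l}]+kA_k[f^{k,l}]+O(1).
\end{aligned}
\end{equation}

\stat{Lemma 2.3.}
There are $n_0\ge2$ and $c_0>0$ such that
$$\max_{k+l\le n_0}|J_{k,l}|\ge c_0$$
for all sufficiently long arcs.
\estat

\begin{proof}
If not, there is a sequence of arcs, with $\tau\to\infty$, along which every jet tends to $0$. We may assume that the points $y$ converge, to $y_0$ say, and that $\zeta_{e^\tau}\to\zeta$.

Fix $k\ge1$ and put
$$b_s:=\zeta(s)\prod_{i=0}^{k-1}(2s+i)\int_0^1(1-r)^{k-1}\Phi_s(y_0,r)\,dr .$$
By (1.5) and (2.1), $\sum_ss^lb_s=0$ for all $l\ge0$. By (A), the function $t\mapsto\sum_sb_se^{st}$ is holomorphic in a strip around $\R$. Its Taylor series at $0$ vanishes, so it is identically zero, and every $b_s$ is $0$.

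Since $\Re s>0$, we conclude that $\int_0^1(1-r)^{k-1}\Phi_s(y_0,r)\,dr=0$ for all $k\geq1$. Thus $\Phi_s(y_0,\cdot)=0$ on $[0,1]$, contradicting Lemma 1.2(i).
\end{proof}

\section*{\S3 Critical arcs}

Call an arc {\it $\eta$-critical} if
$$|J_{0,0}|,\ |J_{0,1}|,\ |J_{1,0}|\ \le\ \eta .$$
By (2.4), this says that the integral of $f$ over the arc and its two first derivatives are all small. Let $B(R,\eta)$ be the set of origins of $\eta$-critical arcs with length in $[R,2R]$.

\stat{Proposition 3.1.}
There are $C,\delta>0$ such that for all large $R$,
$$\mu(B(R,\eta))\le C\eta^\delta\qquad\text{whenever }\eta\ge R^{-\beta/2}.$$
\estat

\begin{proof}
Let $n_0,c_0$ be as in Lemma 2.3. Fix a small $\theta>0$, to be specified in terms of $f$ and $n_0$. We may assume that $\eta$ is small.

List the jets of degrees $2,\dots,n_0$ in order of increasing degree, placing $J_{0,j}$ last among those of degree $j$. Give the $i$-th jet in the list the threshold $\eta^{\theta^i}$. The thresholds increase with $i$, and for small $\eta$ they are all below $c_0$. So on an $\eta$-critical arc there is a first jet which exceeds its threshold.

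If this is the $i$-th jet, put $\e:=\eta^{\theta^{i-1}}$ and let $j+1\ge2$ be its degree. Then one of the following holds.

\smallskip
\noindent{\it Case 1.} All jets of degree at most $j$ are bounded by $\e$, and $|J_{k',l'}|\ge\e^\theta$ for some $k'\ge1$ with $k'+l'=j+1$.

\smallskip
\noindent{\it Case 2.} $|J_{0,j+1}|\ge\e^\theta$, and all other jets of degree at most $j+1$ are bounded by $\e$.

\smallskip
There are finitely many values of $i$. So it suffices to show that, in each case, the set $\mathcal B$ of origins of such arcs with length in $[R,2R]$ has measure at most $C\e^\delta$. Note that $\e\ge\eta\ge R^{-\beta/2}$, whence
$$1/\s(R)\le\e\qquad\text{and}\qquad\e R\ge\sqrt R .$$

\subsection*{Case 1}
If $l'\ge1$, put $(k,l):=(k',l'-1)$ and $E:=\partial_\tau$. If $l'=0$, put $(k,l):=(j,0)$ and $E:=D$. Either way $k\ge1$ and $k+l=j$. Let
$$F:=A_k[f^{k,l}]/\s(R).$$
On an arc as in Case 1 we have, by (2.4) and (2.3),
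$$|F|\le C\e,\qquad |EF|\ge\e^\theta-C\e,\qquad|A_{k-1}[f^{k,l}]|\le C\e\,\s(R).$$

Keep the origin fixed and increase the length by at most $\rho R$, where $\rho:=\e^{1/(1+\beta)}$. By Lemma 2.2(ii) and (2.4), both $EF$ and $A_{k-1}[f^{k,l}]/\s(R)$ change by $O(\rho^\beta)$. As functions of the length $t$, with the origin fixed, the moments satisfy
$$\frac d{dt}\big(t^kA_k[g]\big)=k\,t^{k-1}A_{k-1}[g].$$
Therefore $|F|\le C(\e+\rho^{1+\beta})\le C\e$ on the longer arc. If $\theta<\frac\beta{1+\beta}$, then also $|EF|\ge\frac12\e^\theta$ there.

Thus for each origin in $\mathcal B$, these two inequalities hold on an interval of values of $\tau$ of length at least $c\rho$. By Lemma 2.2(iv), $c\rho\,\mu(\mathcal B)\le C\e^{1-2\theta}$. That is,
$$\mu(\mathcal B)\le C\e^{\frac\beta{1+\beta}-2\theta},$$
which suffices when $\theta$ is small.

\subsection*{Case 2}
Let $g:=f^{2,j-1}$. By (2.3),
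$$g=2f^{1,j}+f^{1,j-1}=4f^{0,j+1}+2f^{0,j}.$$
So on an arc as in Case 2,
$$|A_1[g]|,\ |A_2[g]|\le C\e\,\s(R),\qquad|A_0[g]|\ge\lambda\,\s(R),\qquad\text{where }\lambda:=\e^\theta .$$

Fix $x\in M$. Since $\mu$ is invariant, it is enough to bound the Lebesgue measure of
$$\mathcal T:=\{t\in[0,1]:\ x\uu_{Rt}\in\mathcal B\}$$
uniformly in $x$. Put $P(t):=g_{Rt}(x)/\s(R)$ for $t\in[0,3]$. By (1.3) and (1.4), $P$ is bounded and $\beta$-H\"older, uniformly in $x$ and $R$.

Each $t\in\mathcal T$ has a {\it partner} $t'\in[t+1,t+2]$ with
\begin{equation}\tag{3.1}
\Big|\int_t^{t'}(t'-r)^i\,dP(r)\Big|\le C\e\quad(i=1,2),\qquad|P(t')-P(t)|\ge\lambda .
\end{equation}
We show that (3.1) makes $P$ nearly Lipschitz on pieces of $\mathcal T$. Since $P$ oscillates at all scales, these pieces must be small.

Consider
$$G(t,t'):=\int_t^{t'}(t'-r)(r-t)\,dP(r).$$
Its derivative $\partial_tG=-\int_t^{t'}(t'-r)\,dP$ is bounded, and
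$$\partial_{t'}G=(t'-t)\big(P(t')-P(t)\big)-\int_t^{t'}(t'-r)\,dP(r)$$
is $\beta$-H\"older. At a pair of partners, (3.1) gives $|G|\le C\e$ and $|\partial_{t'}G|\ge\lambda/2$.

Cover the possible pairs $(t,t')$ by $O(\lambda^{-2/\beta})$ squares of side $c\lambda^{1/\beta}$. If $c$ is small, then $|\partial_{t'}G|\ge\lambda/4$ throughout any square which contains a pair of partners. Two such pairs in one square therefore satisfy
$$|t_1'-t_2'|\le C\lambda^{-1}(|t_1-t_2|+\e).$$
The case $i=1$ of (3.1) says that
$$P(t)=\frac1{t'-t}\int_t^{t'}P(r)\,dr+O(\e),$$
and this average is a Lipschitz function of $(t,t')$. Hence $\mathcal T$ is a union of $O(\lambda^{-2/\beta})$ sets $\mathcal T'$, on each of which
\begin{equation}\tag{3.2}
|P(t_1)-P(t_2)|\le C\lambda^{-1}(|t_1-t_2|+\e).
\end{equation}

Let $I\subset[0,1]$ be an interval with $|I|\ge\e$. By Lemma 1.2(ii) and (1.3), the oscillation of $P$ on $I$ is at least $c_1|I|^\beta$. Suppose also that $|I|\le\ell_0:=c\lambda^{1/(1-\beta)}$, with $c$ small. Then by (3.2), the oscillation of $P$ on $\mathcal T'\cap I$ is at most $\frac14c_1|I|^\beta$. So at some point of $I$, the value of $P$ is at distance at least $\frac14c_1|I|^\beta$ from $P(\mathcal T'\cap I)$.

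Since $P$ is $\beta$-H\"older, there is an integer $N\ge2$, depending only on $g$, such that one of the $N$ equal subintervals of $I$ misses $\mathcal T'$. Iterating from scale $\ell_0$ down to scale $\e$ gives
$$\Leb(\mathcal T')\le C(\e/\ell_0)^{\delta_1},\qquad\delta_1:=\frac{-\log(1-1/N)}{\log N}.$$
Only finitely many functions $g$ occur, so $\delta_1$ is bounded below independently of $\theta$. For small $\theta$ we obtain
$$\Leb(\mathcal T)\le C\e^{-2\theta/\beta}\big(\e^{1-\theta/(1-\beta)}\big)^{\delta_1}\le C\e^{\delta_1/2}.\qedhere$$
\end{proof}

\stat{Corollary 3.2.}
For large $R$ and $R^{-\beta/2}\le\eta\le1$, there is $w_R:M\to[0,1]$, with Lipschitz constant at most $\eta^{-2/\beta}$, such that
$$w_R(x\ga_R)=0\quad\forall\ x\in B(R,\eta),\qquad\int_M(1-w_R)\,d\mu\le C\eta^\delta .$$
\estat

\begin{proof}
Let $w_R(y):=\min\{1,\ \eta^{-2/\beta}\dist(y,B(R,\eta)\ga_R)\}$. If $w_R(x\ga_R)<1$, then $x\in B(R,C\eta)$ by Lemma 2.2(iii). Apply Proposition 3.1.
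\end{proof}

\section*{\S4 Proof of the theorem}

For $\kappa\in C_c(\R)$ and $L>0$, write $\kappa_L(v):=L\kappa(Lv)$. A {\it kernel} is a non-negative $\chi\in C_c(\R)$ with $\int\chi=1$.

Fix a Lipschitz function $\psi\ge0$ on $M$. For an interval $I\subset[0,2]$, define a function on $M\times\R$ by
$$\ell_T^\psi(\kappa_L;I)(x,v):=\int_I\psi(x\uu_{Tr})\ \kappa_L\Big(\frac{f_{Tr}(x)}{\s(T)}-v\Big)\,dr .$$
We omit $I$ when $I=[0,1]$. By (1.4), for $L\ge1$ this function vanishes outside a bounded range of $v$. The symbol $\|\cdot\|_p$ refers to the measure $d\mu(x)\,dv$.

\subsection*{Overview}
When $\chi$ is a kernel, $\ell_T^\psi(\chi_L)$ is the occupation density of the rescaled path, seen at resolution $1/L$. The ergodic integrals of $H$ correspond to $L=\s(T)$:
\begin{equation}\tag{4.1}
\frac{\s(T)}T\,S_T(\psi\otimes\chi)(x,z)=\ell_T^\psi(\chi_{\s(T)})\Big(x,-\frac z{\s(T)}\Big).
\end{equation}
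On the other hand, (1.5) gives the behaviour of $\ell_T^\psi(\chi_L)$ for fixed $L$.

We show that little changes between these two resolutions. Proposition 4.1 treats one doubling of $L$, and Lemma 4.2 sums over the doublings. Both concern a typical level $v$. Lemma 4.3 passes to the level at which the orbit starts.

\stat{Proposition 4.1.}
There is $\delta>0$ such that, if $\kappa\in C_c(\R)$ and $\int\kappa=0$, then
$$\|\ell_T^\psi(\kappa_L)\|_1\le CL^{-\delta}\qquad\text{for }1\le L\le\s(T).$$
The constant $C$ depends on $\kappa$ only through bounds for $\|\kappa\|_\infty$ and for its support.
\estat

\begin{proof}
The left side is at most $\|\psi\|_\infty\int|\kappa|$. So we may assume that $L$, and hence $T$, is large. Put
$$\beta_1:=\tfrac{1+\beta}2,\qquad R_*:=TL^{-1/\beta_1},\qquad\eta:=L^{-\theta},$$
where $\theta>0$ is small. Since $\beta<\beta_1$ and $L\le\s(T)\le T$, there is $\e_1>0$ with $R_*\ge T^{\e_1}\ge L^{\e_1}$. So for small $\theta$, Corollary 3.2 applies to every $R\ge R_*/2$.

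\smallskip
\noindent{\it Step 1: removing critical arcs.} Let
$$w(x):=\prod_{R_*/2\le2^j\le T}w_{2^j}(x\ga_{2^j}),\qquad\tilde\psi:=w\psi .$$
There are $O(\log L)$ factors, so
$$\|\ell_T^\psi(\kappa_L)-\ell_T^{\tilde\psi}(\kappa_L)\|_1\le C\int(1-w)\,d\mu\le C\eta^\delta\log L .$$
Since $v$ ranges over a bounded interval, it now suffices to bound $\|\ell_T^{\tilde\psi}(\kappa_L)\|_2^2$ by a negative power of $L$. By construction,
\begin{equation}\tag{4.2}
\begin{gathered}
\text{if $\tilde\psi(x)\ne0$, then no arc with origin $x$}\\
\text{and length in $[R_*,T]$ is $\eta$-critical.}
\end{gathered}
\end{equation}

\smallskip
\noindent{\it Step 2: the second moment.} The function $K(z):=\int\kappa(v)\kappa(v+z)\,dv$ is even, has compact support and has integral $0$. So $K=\mathcal K'$, where $\mathcal K$ has compact support.

Expand the square, integrate in $v$, and use invariance of $\mu$. This gives an integral over the space of arcs:
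$$\|\ell_T^{\tilde\psi}(\kappa_L)\|_2^2=2L\iint\Psi\cdot K\Big(\frac{L\,A_0[f]}{\s(T)}\Big)\,d\mu(y)\,d\tau ,$$
where
$$\Psi(y,\tau):=\frac{e^\tau}T\Big(1-\frac{e^\tau}T\Big)_+\ \tilde\psi(y\ga_{e^{-\tau}})\ \tilde\psi(y\uu_1\ga_{e^{-\tau}}).$$
The functions $\Psi_n:=(1-|\tau-n|)_+\Psi$, $n\in\mathbb Z$, sum to $\Psi$. For a given $n$ put
$$R:=e^n,\qquad F:=\frac{A_0[f]}{\s(R)},\qquad\Lambda:=\frac{L\,\s(R)}{\s(T)},$$
$$I_n:=L\iint\Psi_n\,K(\Lambda F)\,d\mu\,d\tau .$$
We have $|\Psi_n|\le CR/T$, and $\Psi_n=0$ unless $R<eT$. We must bound $\sum_n|I_n|$.

\smallskip
\noindent{\it Step 3: short arcs.} The terms with $R\le eR_*$ contribute at most
$$CLR_*/T=CL^{1-1/\beta_1}.$$

\smallskip
\noindent{\it Step 4: intermediate arcs.} Let $R>eR_*$. Then $\Lambda\asymp L(R/T)^\beta$ by (1.3). Both $\Psi_nK(\Lambda F)$ and $\Psi_n\mathcal K(\Lambda F)$ vanish outside
$$\mathcal S:=\{\Psi_n\ne0,\ |F|\le C/\Lambda\}.$$
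Suppose that $\Lambda\ge\eta^{-2}$. Then $|J_{0,0}|\le\eta$ on $\mathcal S$. By (4.2), at each point of $\mathcal S$ either $|J_{0,1}|>\eta$ or $|J_{1,0}|>\eta$. We have $1/\s(R)\le\eta^2$, so (2.4) gives
\begin{equation}\tag{4.3}
|\nabla F|^2:=(\partial_\tau F)^2+(DF)^2\ge c\eta^2\qquad\text{on }\mathcal S .
\end{equation}
By Lemma 2.2(iv),
\begin{equation}\tag{4.4}
\text{the measure of $\mathcal S$ is at most }C\Lambda^{-1}\eta^{-2}.
\end{equation}
This bound is trivial when $\Lambda<\eta^{-2}$. So in either case
$$|I_n|\le CL\,\frac RT\,\Lambda^{-1}\eta^{-2}\le C\Big(\frac RT\Big)^{1-\beta}\eta^{-2}.$$
The terms with $eR_*<R\le TL^{-1/4}$ therefore contribute at most $CL^{-(1-\beta)/4}\eta^{-2}$.

\smallskip
\noindent{\it Step 5: long arcs.} Let $R>TL^{-1/4}$. Then $\Lambda\ge cL^{3/4}\ge\eta^{-2}$, so (4.3) holds.

We first bound the derivatives of $\Psi_n$. The last two factors of $\Psi$ are products of values of $\psi$ and of the $w_{2^j}$ at points
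$$y\uu_r\ga_{e^{-\tau}}\ga_{R'},\qquad r\in\{0,1\},\quad1\le R'\le T .$$
Under $\partial_\tau$ such a point moves with velocity $-X$. Under $W$ it moves with velocity $R'e^{-\tau}V+(1-2r)X$, because the term in (2.2) containing $U$ vanishes at $r=0$ and $r=1$. Hence, almost everywhere,
$$|E\Psi_n|\le C\,\frac TR\,\eta^{-2/\beta}\log L\qquad(E=\partial_\tau,\,D).$$

Let $\mathcal N:=\max\{|\nabla F|^2,c\eta^2\}$, with $c$ as in (4.3). Then
$$\Psi_nK(\Lambda F)=\frac1\Lambda\sum_{E=\partial_\tau,D}\Psi_n\,\frac{EF}{\mathcal N}\ E\big[\mathcal K(\Lambda F)\big].$$
By Lemma 2.2(i), $EF/\mathcal N$ is $O(\eta^{-1})$ and its derivative along $E$ is $O(\eta^{-2})$. Both fields $E$ preserve the measure, so we may integrate by parts. The new integrand vanishes a.e.\ outside $\mathcal S$. Using (4.4),
$$|I_n|\le C\,\frac L{\Lambda^2}\,\frac TR\,\eta^{-4-2/\beta}\log L\le CL^{-1/4}\,\eta^{-4-2/\beta}\log L .$$
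There are $O(\log L)$ such terms.

For small $\theta$, each of the bounds in Steps 1, 3, 4 and 5 is $O(L^{-\delta})$ for some $\delta>0$.
\end{proof}

\stat{Lemma 4.2.}
There is $\delta>0$ such that, for kernels $\chi,\chi'$ and $1\le L\le L'\le\s(T)$,
$$\Big\|\sup_{I\subset[0,2]}\big|\ell_T^\psi(\chi'_{L'};I)-\ell_T^\psi(\chi_L;I)\big|\ \Big\|_1\le CL^{-\delta}.$$
\estat

\begin{proof}
We may assume that $L$ is large. Write $\Delta(I):=\ell_T^\psi(\chi'_{L'};I)-\ell_T^\psi(\chi_L;I)$.

Telescope $\chi'_{L'}-\chi_L$ through the scales $L',L'/2,L'/4,\dots$. It becomes a sum of terms $\kappa_{L''}$, with one or two values $L''\in[L,L']$ in each dyadic range. The functions $\kappa$ have integral $0$, and are uniformly bounded with uniformly bounded supports. By Proposition 4.1,
$$\|\Delta([0,1])\|_1\le CL^{-\delta}.$$

Let $N:=\lceil L^{1/\beta_1}\rceil$, with $\beta_1=\frac{1+\beta}2$, and cut $[0,2]$ into $2N$ equal cells $I_i$. Put $\lambda:=\s(T/N)/\s(T)$. As in the previous proof, $T/N$ exceeds a fixed positive power of $T$. So $\lambda\asymp N^{-\beta}$, and
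$$1\le cL^{1-\beta/\beta_1}\le\lambda L\le\lambda L'\le\s(T/N).$$
Move $x$ to the point $x\uu_{Tr_i}$, where $r_i$ is the left end of $I_i$, and make an affine change of the variable $v$. This shows that $N\|\Delta(I_i)\|_1$ equals the norm $\|\Delta([0,1])\|_1$ formed with $(T/N,\lambda L,\lambda L')$ in place of $(T,L,L')$. Hence
$$\sum_i\|\Delta(I_i)\|_1\le C(\lambda L)^{-\delta}.$$

If $I'\subset I_i$, then by positivity
$$|\Delta(I')|\le|\Delta(I_i)|+\ell_T^\psi(\chi_L;I_i)\le|\Delta(I_i)|+CL/N .$$
Any interval is a union of cells and at most two parts of cells. So
$$\sup_I|\Delta(I)|\le\sum_i|\Delta(I_i)|+CL^{1-1/\beta_1}.$$
Integrating over $M$ and the bounded range of $v$ proves the lemma.
\end{proof}

\stat{Lemma 4.3.}
There is $\delta>0$ with the following property. Let $\chi,\chi',\chi^0$ be kernels, and let $dP:=\chi^0(z)\,d\mu(x)\,dz$. For $1\le L\le\s(T)$,
$$P\Big(\Big|\frac{\s(T)}TS_T(\psi\otimes\chi')(x,z)-\ell_T^\psi(\chi_L)\Big(x,-\frac z{\s(T)}\Big)\Big|>L^{-\delta}\Big)\le CL^{-\delta}.$$
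\estat

\begin{proof}
In this proof $\delta$ denotes the exponent in Lemma 4.2. Let $\mathcal E\subset M\times\R$ be the set where the supremum in that lemma, with $L'=\s(T)$, exceeds $L^{-\delta/2}$. Its measure is at most $CL^{-\delta/2}$.

Choose $(x,z)$ according to $P$, and choose $r_0$ uniformly in $[0,1]$, independently. Then $(x\uu_{Tr_0},z)$ also has law $P$. By (4.1), the difference in the statement, evaluated at this point, equals
$$\ell_T^\psi(\chi'_{\s(T)};I)(x,v)-\ell_T^\psi(\chi_L;I)(x,v),$$
where $I=[r_0,r_0+1]$ and $v=(f_{Tr_0}(x)-z)/\s(T)$. So it is at most $L^{-\delta/2}$ in absolute value, unless $(x,v)\in\mathcal E$.

The pair $(x,v)$ has density $\ell_T^1(\chi^0_{\s(T)})$. We may assume that $\delta\le1$, and we put $L_1:=L^{\delta/4}$. By Lemma 4.2, this density is within $CL_1^{-\delta}$ in $L^1$ of $\ell^1_T(\chi^0_{L_1})$, which is bounded by $CL_1$. So the probability that $(x,v)\in\mathcal E$ is at most $CL^{-\delta/4}+CL^{-\delta^2/4}$. The lemma follows, with exponent $\delta^2/4$.
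\end{proof}

\subsection*{Completion of the proof}

\subsubsection*{Existence of the local time}
For a kernel $\chi$, define the continuous function
$$Y_{\zeta,L}(y):=\int_0^1\chi_L(\Phi^\zeta(y,r))\,dr\qquad(\zeta\in\K,\ y\in M).$$
Fix $L$. The functions $r\mapsto\chi_L(\Phi^\zeta(y,r))$ form an equicontinuous family. By (1.5) and unique ergodicity of the horocycle flow,
$$\ell_T^\psi(\chi_L)\Big(x,-\frac z{\s(T)}\Big)-\mu(\psi)\,Y_{\zeta_T,L}(x\ga_T)\xrightarrow[T\to\infty]{}0,$$
uniformly for $x\in M$ and bounded $z$. By Lemma 4.3,
\begin{equation}\tag{4.5}
\varlimsup_{T\to\infty}P\Big(\Big|\frac{\s(T)}TS_T(\psi\otimes\chi')-\mu(\psi)Y_{\zeta_T,L}(x\ga_T)\Big|>2L^{-\delta}\Big)\le CL^{-\delta}.
\end{equation}

Take $\psi=1$, and let $T\to\infty$ with $\zeta_T\to\zeta$. Comparing (4.5) for two values $L\le L'$ gives
$$\mu\big(|Y_{\zeta,L}-Y_{\zeta,L'}|>5L^{-\delta}\big)\le CL^{-\delta}\qquad\forall\ \zeta\in\K .$$
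This remains true if the two functions are formed with different kernels. So $Y_{\zeta,L}$ converges in measure as $L\to\infty$, uniformly in $\zeta$, to a finite limit $Y_\zeta$ which does not depend on the kernel. In particular $\zeta\mapsto Y_\zeta$ is continuous in measure, and the family $(Y_\zeta)$ is tight.

Squeezing $\frac12 1_{[-1,1]}$ between continuous functions shows that $Y_\zeta$ is the limit in measure of
$$Y^\e_\zeta(y):=\tfrac1{2\e}\Leb\{r\in[0,1]:|\Phi^\zeta(y,r)|\le\e\}.$$

\subsubsection*{Positivity}
Fix $y$ and $\e\le1$. Cover the range of $\Phi^\zeta(y,\cdot)$ on $[0,1]$ by $O(1/\e)$ disjoint intervals of length $\e$. Let $\mathcal T_1,\mathcal T_2,\dots\subset[0,1]$ be their preimages. By the cocycle identity, for $r_0\in\mathcal T_i$,
$$Y^\e_\zeta(y\uu_{r_0})\ge\tfrac1{2\e}\Leb(\mathcal T_i\cap[r_0,1]).$$
The set of $r_0\in\mathcal T_i$ for which the right side is less than $\lambda$ has measure at most $2\e\lambda$. Summing over $i$ and integrating over $y$ gives $\mu(Y^\e_\zeta<\lambda)\le C\lambda$. Hence
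\begin{equation}\tag{4.6}
\mu(Y_\zeta<\lambda)\le C\lambda\qquad(\lambda>0,\ \zeta\in\K).
\end{equation}
This proves (b).

\subsubsection*{Ergodicity}
Let $L\to\infty$ in (4.5). Since $\chi^0$ is arbitrary, (c) holds for every $F=\psi\otimes\chi'$. By (4.6), $S_T(1\otimes\chi')\to\infty$ in measure on sets of finite measure. By monotonicity this also holds a.e., so $H$ is conservative.

Fix a strictly positive $\rho\in L^1(m)$. By Hopf's ratio ergodic theorem,
$$\Pi F:=\lim_{T\to\infty}S_T(F)/S_T(\rho)$$
exists a.e.\ and defines a bounded linear map $L^1(m)\to L^1(\rho\,dm)$.

Let $F_0:=1\otimes\chi'$. For $F=\psi\otimes\chi''$, with $\chi''$ any kernel, (c) and (4.6) give $S_T(F)/S_T(F_0)\to m(F)$ in measure. Thus $\Pi F=m(F)\,\Pi F_0$. These $F$ span a dense subspace, so the identity holds on all of $L^1(m)$.

Taking $F=\rho$ shows that $\Pi F_0$ is constant. If $A$ is an invariant set, then $1_A=\Pi(\rho1_A)$ is therefore constant. This proves (a).

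\subsubsection*{The limit law}
By (a) and Hopf's theorem, $S_T(F)/S_T(F_0)\to m(F)$ a.e.\ for every $F\in L^1(m)$. Since the $Y_\zeta$ are tight, (c) passes from $F_0$ to $F$.

Finally, suppose that $T_i\to\infty$ and $\zeta_{T_i}\to\zeta$. By continuity in measure, we may replace $Y_{\zeta_{T_i}}$ by $Y_\zeta$ in (c). The geodesic flow is mixing, so $Y_\zeta(x\ga_{T_i})$ tends in law to $Y_\zeta$ under every probability $P\ll m$. This proves (d).\qed

\section*{\S5 Applications}

In the first two corollaries, $f$ is as in the theorem.

\subsection*{The error term in horocycle equidistribution}
The error $f_t(x)$ has typical size $\s(t)$. The theorem measures how long it stays in a bounded interval.

\stat{Corollary 5.1.}
Let $I\subset\R$ be a bounded interval. If $T_i\to\infty$ and $\zeta_{T_i}\to\zeta$, then on $(M,\mu)$,
$$\frac{\s(T_i)}{T_i}\,\Leb\{t\in[0,T_i]:\ f_t(x)\in I\}\ \dto\ |I|\,Y_\zeta .$$
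\estat

\begin{proof}
Let $I^-\subset I\subset I^+$ be obtained by moving both ends of $I$ by $\e$. For $|z|<\e$, the time in question lies between $S_{T_i}(1_{M\times I^-})(x,z)$ and $S_{T_i}(1_{M\times I^+})(x,z)$. Apply (d) and let $\e\to0$.
\end{proof}

\subsection*{Occupation densities}

\stat{Corollary 5.2.}
For every $\zeta\in\K$ and a.e.\ $y\in M$, the image of Lebesgue measure on $[0,1]$ under $r\mapsto\Phi^\zeta(y,r)$ is absolutely continuous.
\estat

\begin{proof}
In Lemma 4.2 take $\psi=1$ and $\chi'=\chi$, fix $L$ and $L'$, and let $T\to\infty$ with $\zeta_T\to\zeta$. By (1.5), the functions
$$(y,v)\mapsto\int_0^1\chi_L(\Phi^\zeta(y,r)-v)\,dr$$
are Cauchy in $L^1(M\times\R)$ as $L\to\infty$. For a.e.\ $y$, their limit is a density for the image measure.
\end{proof}

\subsection*{All indices occur}

\stat{Corollary 5.3.}
For every $\gamma\in(0,1)$ there are a hyperbolic surface of genus $2$ and a real analytic $f$ whose real extension is distributionally stable, with $a(T)$ regularly varying of index $\gamma$. For $\gamma\ne\frac12$ one can take $a(T)=T^\gamma$.
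\estat

\begin{proof}
The first non-zero eigenvalue of the Laplacian is a continuous function on the connected moduli space of genus $2$. It takes arbitrarily small values, and values above $\frac14$ [Bu]. So there is a surface with $s:=1-\gamma\in\Sigma$.

Consider the Casimir eigenspace with eigenvalue $s(1-s)$. Its $SO(2)$-finite vectors are real analytic, and are dense among its smooth vectors.

If $s\neq\frac12$, Theorem 1.1 provides a real analytic, real valued $g$ in this space with $\phi_s[g]\ne0$. Put $f:=(Z-(1-s))g$. By (1.2),
$$\phi_{1-s}[f]=0,\qquad\phi_s[f]=(2s-1)\phi_s[g]\ne0,$$
and all other coefficients vanish. So $\s(T)=T^s$ and $\K$ is trivial.

If $s=\frac12$, choose such a function $f$ with $\phi_*[f]\ne0$. Then $\K$ is trivial and $a(T)\sim\sqrt T/\log T$.
\end{proof}

\subsection*{Remarks}
Three questions are left open. We do not know whether $Y_\zeta$ has finite mean. We do not know whether its law really depends on $\zeta$ when $\K$ is non-trivial. Finally, our proof does not cover smooth functions which violate (A), a condition used only in Lemma 2.3.

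\end{document}
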